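\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Fast generation of random graphs with arbitrary degree sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that generates an almost uniformly random simple graph with any given graphical degree sequence in expected time $\Ot(n^3)$, where $n$ is the number of vertices. For graphs with $m$ edges the time is also $\Ot(n^{3/2}m)$. Nothing is assumed about the degrees. Polynomial-time samplers in this generality were found only recently, and their analysis gives $O(n^8)$ steps for the switch chain and time $\Ot(n^5)$ for the Curveball chain. We also obtain an exactly uniform sampler with expected running time $\Ot(\min\{n^2m,\,n^{1/2}m^2\})$. Both algorithms use a new switching chain whose relaxation costs $\Ot(n^2)$ time on every degree sequence.
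\end{abstract}

\section{Introduction}

Let ${\bf d}=(d_1,\ldots,d_n)$ be a graphical sequence with sum $2m$. How quickly can one produce a uniformly random simple graph with these degrees? Such graphs are the standard null model for observed networks. The user of a null model does not choose the degrees, so one wants an algorithm that is fast for all of them.

The fast algorithms in the literature restrict ${\bf d}$. The switching algorithm of McKay and Wormald~\cite{MW} needs maximum degree $O(m^{1/4})$. Gao and Wormald~\cite{GW} extended the method to power-law sequences with exponent above $2.8811$, and the expected time for those sequences was later made linear~\cite{AGW,AMPTW}. Riordan and Wormald~\cite{RW} achieve linear time for regular graphs of degree $O(\sqrt n)$. Markov chains reach further, at a higher polynomial cost, but for a long time they were known to work only under conditions such as P-stability~\cite{JS}.

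The restrictions were removed in 2026. Fu, Qin and Wang~\cite{FQW} proved that the switch chain mixes rapidly for all bipartite degree sequences. OpenAI~\cite{OAI} then proved the mixing bound $2n^8$ for all graphical sequences, and derived an exact sampler. The proof in~\cite{OAI} shows that the Curveball chain~\cite{CBS}, which redistributes the neighbours of two random vertices, has spectral gap at least $1/\binom n2$. Running that chain takes time $\Ot(nm^2)$, where $\Ot$ hides a fixed power of $\log n$. This is $\Ot(n^5)$ for dense graphs, and it is the best bound for general sequences that we know how to extract from the literature.

In this paper we reduce the exponent from five to three. We assume without loss of generality that $n\ge4$ and $d_1\ge\cdots\ge d_n\ge1$. Put
\[
R_i=\min\{d_i^2,n\},\qquad R=\sum_{i=1}^nR_i,\qquad\text{so that}\qquad n\le 2m\le R\le\min\{n^2,\,2m\sqrt n\}.
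\]
Time is measured on a random access machine with words of $O(\log n)$ bits and access to uniform random integers. Our main result concerns an approximate sampler, which we call ADS*.

\begin{thm}\label{thm:approx}
For every graphical sequence ${\bf d}$ and every $0<\epsilon\le1/2$, ADS* outputs a simple graph with degree sequence ${\bf d}$ whose distribution is within $\epsilon$ of uniform in total variation. Its expected running time is $\Ot(nR\log(1/\epsilon))$, and in particular $\Ot(n^3\log(1/\epsilon))$.
\end{thm}

The same switchings give an exact sampler, ADS.

\begin{thm}\label{thm:exact}
For every graphical sequence ${\bf d}$, ADS outputs an exactly uniform simple graph with degree sequence ${\bf d}$ in expected time $\Ot(mR)$.
\end{thm}

For example, the power-law sequences of~\cite{GW} with exponent $2<\gamma<3$ have $m=O(n)$ and $R=O(n^{(5-\gamma)/2})$, so both bounds are below $n^{5/2}$ for fixed $\epsilon$. Once a sample is available, each further $\Ot(R)$ time halves the maximal correlation with it (Lemma~\ref{lem:round}). For dense graphs this is, up to logarithms, the time needed to write a graph down.

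We do not reach nearly linear time for the first sample. For dense graphs Theorem~\ref{thm:approx} is a factor $n$ above the size of the output, and the specialised algorithms above remain faster where they apply.

The analysis builds on~\cite{FQW,OAI}, which follow Caputo~\cite{Cap} in reducing the spectral gap to an inequality for three vertices. Our main technical result, Lemma~\ref{lem:triple}, shows that this inequality holds with an explicit surplus. The surplus lets us perform most switchings far less often than the Curveball chain would. The other new ingredients are a way of selecting switchings at these reduced rates in polylogarithmic time, and a starting distribution whose density is at most $n^{O(n)}$.

Section~\ref{sec:general} describes the algorithms, and Section~\ref{sec:first} treats their first stage. The theorems are proved in Sections~\ref{sec:approx} and~\ref{sec:exact}. The second stage is defined and analysed in Section~\ref{sec:second}. Two local inequalities and the implementation are in the Appendix.

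\section{General description}\label{sec:general}

Let $\Omega$ be the set of simple graphs on $[n]$ with degree sequence ${\bf d}$, and let $\mu$ be the uniform measure on $\Omega$. Inner products and norms refer to the uniform measure on the set under discussion. Put $\ell=\lceil\log_2n\rceil$. The letter $C$ denotes absolute constants, and $A\lesssim B$ means $A\le CB$. We write $N(i)$ for the neighbourhood of $i$, and $N[i]=N(i)\cup\{i\}$.

If $u\in N(j)\setminus N[i]$ and $v\in N(i)\setminus N[j]$, the {\em switching} $(i,j;u,v)$ replaces the edges $ju,iv$ by $iu,jv$. Its inverse is $(i,j;v,u)$. It is classical that switchings connect $\Omega$; see~\cite{FHM}.

ADS* has two stages. A chain started at a fixed graph has to remove $\log|\Omega|$ units of relative entropy, which can be of order $m$. The first stage lowers this to $O(n\log n)$ by solving one optimisation problem with random weights.

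\begin{lemma}\label{lem:start}
The first stage outputs a graph of $\Omega$ in time $\Ot(n^2\log(1/\epsilon))$. There is an event $\mathcal A$ of probability at least $1-\epsilon/2$ such that, for every $G\in\Omega$,
\[
\pr(\mathcal A\text{ holds and the output is }G)\le n^{Cn}/|\Omega|.
\]
\end{lemma}

The second stage is a sequence of {\em rounds}. In a round, each vertex $i$ attempts about $R_i$ switchings, up to logarithmic factors, with vertices $j>i$.

\begin{lemma}\label{lem:round}
From any graph in $\Omega$, a round takes expected time $\Ot(R)$. Its transition matrix $\widehat K$ is symmetric, and $\|\widehat Kf\|\le\frac12\|f\|$ for every $f$ of mean zero. The matrix $\widehat K$ is rational and can be computed in time $n^{O(m)}$.
\end{lemma}

ADS omits the first stage. It runs more rounds, and removes the remaining error by a computation that is very rarely performed.

\section{First stage: a warm start}\label{sec:first}

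Optimising a randomly perturbed objective is known in statistics as perturb-and-MAP~\cite{PY}. We use it with logistic weights. The reason is that, for fixed dual variables, the optimality conditions then describe the $\beta$-model, in which all graphs with the same degrees are equally likely~\cite{BH,CDS}.

\subsection{Definition}

Let $\zeta=1+n^{-2}$, $p(t)=1/(1+\zeta^t)$ and $B=4n^2\ell$. Give each unordered pair $e$ of vertices an independent integer weight $\xi_e\in[-B,B]$ with
\begin{equation}\label{weights}
\pr(\xi_e=t)\le(1+Cn^{-2})\bigl(p(t)-p(t+1)\bigr).
\end{equation}
Since $p(B)=1-p(-B)\le n^{-4}$, such a distribution is obtained by truncating and then rounding to $O(\ell)$ bits.

Find a $0/1$ matrix $Y$, with zero diagonal and with row and column sums ${\bf d}$, that maximises $\sum_{u\ne v}\xi_{uv}Y_{uv}$. This is a minimum cost flow problem with $O(n)$ vertices and polynomially bounded integer data. By~\cite[Theorem 1.4]{BLL} it can be solved with high probability in time $\Ot(n^2)$. Run that algorithm $O(\log(1/\epsilon))$ times and keep the best feasible answer. If there is none, use the adjacency matrix of the Havel--Hakimi graph. Let $\mathcal A$ be the event that $Y$ is optimal.

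Put $x=(Y+Y^{T})/2$. We round $x$ as in~\cite{FHM}. The pairs with $x_e=1/2$ form a graph $J(x)$ with all degrees even. Follow an Euler tour of each component of $J(x)$, rounding up and down alternately. This preserves all degrees, except in components with an odd number of edges. In such a component the degree of the initial vertex changes by $+1$ or $-1$, as we choose.

The number of odd components is even, since $\sum_ex_e=m$. Pair them up. If $u$ and $v$ are the initial vertices of two paired components, then $x_{uv}\in\{0,1\}$. Replace $x_{uv}$ by $1-x_{uv}$, and choose the two signs to compensate. The result is a graph in $\Omega$, which is the output.

\subsection{Proof of Lemma~\ref{lem:start}}

Only the probability bound remains to be shown. Suppose that $Y$ is optimal. Shortest paths in the residual network give optimal integer dual variables $\alpha_u,\alpha'_v$ of absolute value at most $2nB$. The matrix $Y^T$ is also optimal, and hence so is $x$. Put $\beta_u=(\alpha_u+\alpha'_u)/2$ and $\beta_{uv}=\beta_u+\beta_v$. Averaging the complementary slackness conditions for $(u,v)$ and $(v,u)$ gives
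\begin{equation}\label{slack}
\xi_e\ge\beta_e\ \text{ if }x_e>0,\qquad \xi_e\le\beta_e\ \text{ if }x_e<1.
\end{equation}
There are $n^{O(n)}$ possible vectors $\beta$.

Now fix $\beta$ and $x$, and write $p_e=p(\beta_e)$. Up to the factor $1+Cn^{-2}$ in~\eqref{weights}, the events $\xi_e\ge\beta_e$, $\xi_e\le\beta_e$ and $\xi_e=\beta_e$ have probabilities at most $p_e$, $\zeta(1-p_e)$ and $n^{-2}p_e(1-p_e)$ respectively. So~\eqref{slack} has probability at most
\[
Cn^{-2|J(x)|}\prod_ep_e^{x_e}(1-p_e)^{1-x_e},
\]
where $|J(x)|$ counts edges. The product equals $\zeta^{-\sum_v\beta_vd_v}\prod_e(1-p_e)$. This is also the probability of any one graph of $\Omega$ when edges appear independently with probabilities $p_e$. It is therefore at most $1/|\Omega|$.

Given the output $G$, the vector $x$ is determined by $J(x)$ and by the at most $n$ pairs $uv$ that were toggled. Also $\sum_Jn^{-2|J|}\le(1+n^{-2})^{n^2}\le e$, where $J$ ranges over all graphs on $[n]$. Summing over $\beta$, $J(x)$ and the toggled pairs proves the lemma. \qed

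\section{Proof of Theorem~\ref{thm:approx}}\label{sec:approx}

ADS* runs the first stage and then $t=\lceil Cn\ell+\log_2(2/\epsilon)\rceil$ rounds, with $C$ as in Lemma~\ref{lem:start}. Let $f(G)=|\Omega|\,\pr(\mathcal A\text{ holds and the first stage outputs }G)$. Then $\E f=\pr(\mathcal A)$ and $\|f\|\le n^{Cn}$. By Lemma~\ref{lem:round},
\[
\E\bigl|\widehat K^tf-\pr(\mathcal A)\bigr|\le2^{-t}n^{Cn}\le\epsilon/2.
\]
The complement of $\mathcal A$ contributes at most $\epsilon/2$ to the total variation distance. The expected time is $\Ot(n^2\log(1/\epsilon)+tR)$, which is as claimed because $R\ge n$. \qed

\section{Proof of Theorem~\ref{thm:exact}}\label{sec:exact}

We use the rare correction of G\"obel, Liu, Manurangsi and Pappik~\cite{GLMP}. Let $\nu$ be the distribution after $t=C'm\ell$ rounds from the Havel--Hakimi graph, where $C'$ is a large integer. Put $\eta=2^{2m\ell-t}$. Lemma~\ref{lem:round} gives $|\nu(G)-\mu(G)|\le2^{-t}$, and $|\Omega|\le2^{2m\ell}$. Hence $\nu\le(1+\eta)\mu$, and
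\[
\nu'=\bigl(\mu-(1-\eta)\nu\bigr)/\eta
\]
is a probability distribution. With probability $1-\eta$, ADS performs the $t$ rounds and outputs the result. Otherwise it computes $\nu'$ exactly and samples from it. The output has distribution $\mu$. The second branch takes expected time $n^{O(m)}t^{O(1)}$, with implied constants independent of $C'$. So it adds $O(1)$ to the expected time when $C'$ is large, and the total is $\Ot(tR)=\Ot(mR)$. \qed

\section{Second stage: switchings at reduced rates}\label{sec:second}

We first define an idealised round, which may draw a uniform element of $D_{ij}=N(i)\triangle N(j)$ at no cost. The Appendix shows how to supply these elements.

\subsection{The switching step}

For distinct vertices $i,j$ let $b_{ij}=|N(j)\setminus N[i]|$. For $i<j$ let
\[
w_{ij}=\sum_{k>j}b_{ik}.
\]
We would like vertex $i$ to select each pair $(u,j)$ with $u\in N(j)\setminus N[i]$ with probability about $1/(b_{ij}+w_{ij})$. These numbers are too expensive to maintain. The type I step below achieves at least this probability, up to logarithms, without computing them. The type II step deals with one exceptional configuration.

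For $0\le t\le\ell$, let $\kappa_t(u)$ be the $2^t$-th largest label in $N(u)$, or $0$ if $d_u<2^t$. The {\em $t$-th list} of $i$ consists of the vertices outside $N[i]$ in decreasing order of $\kappa_t$, with ties broken by label. The {\em multiplicity} of a vertex is the number of vertices with the same neighbourhood, including itself.

\begin{definition}\rm
A {\em step at $i$} is of type I or type II, each with probability $1/2$. All choices below are uniform.

{\em Type I.} Choose $t,r\in\{0,\ldots,\ell\}$. Choose one of the first $2^r$ positions in the $t$-th list of $i$, and let $u$ be the vertex there. Choose one of the first $2^{t+1}$ positions in $N(u)$, arranged in decreasing order, and let $j$ be the vertex there. Write $\rho_I(G;u,j)$ for the total probability of selecting $(u,j)$ in the current graph $G$. Choose $v\in D_{ij}$. If $j>i$ and $(i,j;u,v)$ is a switching, leading to $G'$, perform it with probability $\min\{1,\rho_I(G';v,j)/\rho_I(G;u,j)\}$.

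{\em Type II.} Choose $t\in\{0,\ldots,\ell\}$, and choose $j$ among the vertices of degree $d_i$ and multiplicity at most $2^t$. Write $\rho_{II}(G;j)$ for the total probability of selecting $j$. Choose $u,v\in D_{ij}$ independently. If $j>i$ and $(i,j;u,v)$ is a switching, leading to $G'$, perform it with probability $\min\{1,\rho_{II}(G';j)/\rho_{II}(G;j)\}$.

In all other cases, including a vacant position or an empty set, nothing changes.
\end{definition}

The switching leaves $D_{ij}$ unchanged, so the transition matrix $M_i$ of a step is symmetric. A {\em visit to $i$} repeats the following: stop with probability $1/(R_i+1)$, and otherwise make a step at $i$. Its transition matrix is
\[
B_i=(I+A_i)^{-1},\qquad\text{where }A_i=R_i(I-M_i).
\]
An {\em idealised round} consists of $C_1n\ell^2$ visits to independent uniform vertices, for a large constant $C_1$.

\begin{lemma}\label{lem:rate}
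If $j>i$ and $u\in N(j)\setminus N[i]$, then $\rho_I(G;u,j)\ge1/\bigl(4(\ell+1)^2(b_{ij}+w_{ij})\bigr)$.
\end{lemma}

\begin{proof}
Choose $t$ with $2^t\le|N(u)\cap[j,n]|<2^{t+1}$, and let $u$ be in position $z$ of the $t$-th list. Each of the first $z$ vertices in this list has at least $2^t$ neighbours in $[j,n]$. Hence $z2^t\le\sum_{k\ge j}b_{ik}=b_{ij}+w_{ij}$. Choose $r$ with $z\le2^r<2z$. These values of $t$ and $r$ alone contribute $(\ell+1)^{-2}2^{-r-t-1}$ to $\rho_I(G;u,j)$.
\end{proof}

\subsection{Trades}

Fix $i<j$, and call $X=D_{ij}\setminus\{i,j\}$ the {\em pool} of the pair. The {\em $ij$-fibre} $F$ of a graph consists of all graphs in $\Omega$ obtained by redistributing the pool between $i$ and $j$. The numbers $s=|X|\le2d_i$ and $b=b_{ij}\le s/2$ are constant on $F$, and $F$ may be identified with the $b$-subsets $N(j)\cap X$ of $X$. A Curveball {\em trade} moves to a uniform element of $F$.

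Let $h_{ij}f$ be $f$ minus its average over the $ij$-fibre. This is an orthogonal projection. Put $H=\sum_{i<j}h_{ij}$. The kernel of $H$ consists of the constants, since switchings connect $\Omega$. For a triple $T$ of vertices put
\[
Q_T(\psi)=\Bigl\|\sum_{a\subset T}h_a\psi\Bigr\|^2-\sum_{a\subset T}\|h_a\psi\|^2,
\]
where $a$ ranges over pairs. The following lemma is from~\cite{OAI}. A proof is included in the Appendix for completeness.

\begin{lemma}\label{lem:disjoint}
For every $\psi$ we have $\sum_a\|h_a\psi\|^2+\sum_TQ_T(\psi)\le\|H\psi\|^2$.
\end{lemma}

It is proved in~\cite{FQW,OAI} that $Q_T\ge0$. We show that $Q_{\{i,j,k\}}(\psi)$ controls a fraction of about $b_{ik}/d_i$ of $(h_{ij}\psi)^2$. This is false in one configuration, which we now describe.

Call $F$ {\em special} if $d_i=d_j$ and $b=2$. Then $s=4$ and $|F|=6$. Each of the three partitions $X=\{u,u'\}\cup\{v,v'\}$ defines, up to sign, a function $\varphi$ on $F$. It equals $1$ when $N(i)\cap X$ is $\{u,v\}$ or $\{u',v'\}$, it equals $-1$ when $N(i)\cap X$ is $\{u,v'\}$ or $\{u',v\}$, and it is $0$ otherwise. These three functions span distinct lines.

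For a special fibre, call $k\notin\{i,j\}$ a {\em copy} if $d_k=d_i$ and $N(k)=(N(i)\cap N(j))\cup Y$ for some $2$-subset $Y$ of $X$. The {\em class} of the copy is the partition $\{Y,X\setminus Y\}$, and $\Pi_k$ is the orthogonal projection onto the corresponding $\varphi$. Call $k$ {\em negligible} if it is adjacent to $i$ or $j$ and $b_{ik}\le2$ throughout $F$. Every other $k\notin\{i,j\}$ is {\em ordinary}. For a fibre that is not special, every $k\notin\{i,j\}$ is ordinary.

Given $\psi$, let $g$ be the restriction of $h_{ij}\psi$ to $F$, and let $\E_F$ denote the average over $F$. Put $V_k=b_{ik}+\E_Fb_{ik}$ if $b\ge2$, and $V_k=b_{ik}$ otherwise. Define
\[
Z_k(F)=\begin{cases}\E_F[V_kg^2]&\text{if $k$ is ordinary,}\\ \E_F[(g-\Pi_kg)^2]&\text{if $k$ is a copy,}\\ 0&\text{if $k$ is negligible.}\end{cases}
\]

\begin{lemma}\label{lem:triple}
If $i<j$, $k\notin\{i,j\}$ and $d_k\le d_j$, then $\sum_F\mu(F)Z_k(F)\lesssim d_i\,Q_{\{i,j,k\}}(\psi)$, where the sum is over all $ij$-fibres. In particular, $Q_T\ge0$ for every $T$.
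\end{lemma}

The proof is in the Appendix.

\subsection{Comparing a trade with switching steps}

Let $F$ be an $ij$-fibre with $i<j$, and let $g$ be as above. Define
\begin{align*}
\cost(F)&=\E_Fg^2+\frac1{d_i}\sum_{k\notin\{i,j\}:\ d_k\le d_j}Z_k(F),\\
\mathcal E_F(f)&=\frac{R_i}{|F|}\sum_{\{G,G'\}\subset F}M_i(G,G')\bigl(f(G)-f(G')\bigr)^2 .
\end{align*}

\begin{lemma}\label{lem:fibre}
For every $f$ we have $(\E_F[gf])^2\lesssim\ell^2\cost(F)\,\mathcal E_F(f)$.
\end{lemma}

\begin{proof}
We may assume $b\ge1$. Write $w=w_{ij}$ and $\bar w=\E_Fw$. Since $|D_{ij}|\le s+2$, Lemma~\ref{lem:rate} gives
\begin{equation}\label{rate}
M_i(G,G')\gtrsim\frac1{\ell^2s\,(b+w(G)+w(G'))}
\end{equation}
whenever $G,G'\in F$ differ by a switching, which we denote by $G\sim G'$.

Let $Lf(G)=s^{-1}\sum_{G'\sim G}(f(G)-f(G'))$ be the Bernoulli--Laplace operator on $F$. Its eigenvalues are $r(s+1-r)/s$ for $0\le r\le b$~\cite{DS}, so $L\ge I$ on functions of mean zero. Each $b_{ik}$ is an affine function of the indicators $\one[u\in N(j)]$, $u\in X$. It follows that $Lw=w-\bar w$.

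Let $g_0$ be any function of mean zero on $F$. Put $\phi=L^{-1}g_0$ and
\[
\Gamma(G)=\frac1{2s}\sum_{G'\sim G}(\phi(G)-\phi(G'))^2,\qquad\text{so that}\qquad\Gamma=\phi g_0-\tfrac12L(\phi^2).
\]
Then $\E_F\Gamma\le\E_Fg_0^2$, and
\[
\E_F[w\Gamma]=\E_F\bigl[w\phi g_0-\tfrac12w\phi^2\bigr]+\tfrac12\bar w\,\E_F\phi^2\le\tfrac12\E_F[(w+\bar w)g_0^2].
\]
Write $\E_F[g_0f]=\E_F[fL\phi]$ as a sum over pairs $G\sim G'$, and apply Cauchy--Schwarz with weights $b+w(G)+w(G')$. By~\eqref{rate},
\begin{equation}\label{lift}
(\E_F[g_0f])^2\lesssim\frac{\ell^2}{R_i}\,\E_F[(b+2w)\Gamma]\,\mathcal E_F(f)\le\frac{\ell^2}{R_i}\,\E_F[(b+w+\bar w)g_0^2]\,\mathcal E_F(f).
\end{equation}

{\em Case 1: $b\ge2$ and $F$ is not special.} Apply~\eqref{lift} to $g$, noting that $b\le d_i\le R_i$.

{\em Case 2: $b=1$.} Each $b_{ik}$ varies by at most $1$ on $F$, so $\bar w\le w+n$. If $R_i=n$, then~\eqref{lift} again suffices. Suppose that $R_i=d_i^2$. Any two of the $s$ graphs in $F$ differ by a switching. Let $G_*$ minimise $w$ on $F$. By Cauchy--Schwarz and~\eqref{rate},
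\[
(\E_F[gf])^2=\bigl(\E_F[g\,(f-f(G_*))]\bigr)^2\lesssim\frac{\ell^2s}{R_i}\,\E_F[(1+w)g^2]\,\mathcal E_F(f).
\]
This suffices because $s/R_i\le2/d_i$.

{\em Case 3: $F$ is special.} Choose a class with the largest number of copies, and call these copies {\em main}. Let $\varphi$ be the function of this class and $\Pi$ the projection onto it. Let $n'$ be the number of vertices outside $\{i,j\}$ that have degree $d_i$ and are not main copies. We claim that
\begin{equation}\label{few}
(n'+1)\,\E_Fg^2\lesssim d_i\cost(F).
\end{equation}
There are at most $2d_i$ negligible vertices. Next, let $k$ be ordinary with $d_k=d_i$. If $b_{ik}=0$ then $N(i)\setminus\{j,k\}=N(k)\setminus\{i,j\}$. The second set is constant on $F$ and the first is not, so $b_{ik}$ is not identically zero. Thus $V_k\ge1/6$ and $\E_Fg^2\le6Z_k(F)$. Finally, match the copies $k$ of either other class to distinct main copies $k'$. The two lines are distinct, so $\E_Fg^2\lesssim Z_k(F)+Z_{k'}(F)$. This proves~\eqref{few}.

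Apply~\eqref{lift} to $g_0=g-\Pi g$. Since $|F|=6$, we have $\max V_k\le7\min V_k$. Hence $\E_F[V_kg_0^2]\lesssim Z_k(F)$ for ordinary $k$. For all other $k$ we have $V_k\le4$. So the same bound holds for main copies, and the remaining vertices contribute at most $4(n'+2d_i)\E_Fg^2$ in total. By~\eqref{few}, the required inequality holds for $g_0$.

It remains to treat $\Pi g$. The four graphs on which $\varphi\ne0$ form a cycle of switchings, along which $\varphi$ alternates in sign. In each of them, $j$ has a different neighbourhood from $i$ and from the main copies, so its multiplicity is at most $n'+1$. Take $t$ with $n'+1\le2^t<2(n'+1)$. The main copies have at most two distinct neighbourhoods, so at most $n'+2+2^{t+1}$ vertices of degree $d_i$ have multiplicity at most $2^t$. The type II step therefore gives $M_i(G,G')\gtrsim1/(\ell(n'+1))$ along the cycle. Hence
\[
(\E_F[f\,\Pi g])^2\lesssim\frac{\ell(n'+1)}{R_i}\,\E_F[g^2]\,\mathcal E_F(f),
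\]
and~\eqref{few} completes the proof.
\end{proof}

\subsection{The spectral gap}

As in proofs of the Brascamp--Lieb variance inequality, we solve a Poisson equation and use the surplus to pay for slow rates. We must also show that little is lost by grouping the steps at $i$ into visits.

\begin{lemma}\label{lem:gap}
If $C_1$ is large enough, the transition matrix $K$ of an idealised round satisfies $\|Kf\|\le\frac14\|f\|$ for every $f$ of mean zero.
\end{lemma}

\begin{proof}
Solve $H\psi=f$, and put $g_i=\sum_{j>i}h_{ij}\psi$, so that $f=\sum_ig_i$. We first show that
\begin{equation}\label{stars}
\sum_i\|g_i\|^2\le8\ell^2\|f\|^2.
\end{equation}
For $S\subseteq[n]$, expanding the squares gives
\[
\Sigma(S):=\sum_{i\in S}\Bigl\|\sum_{j\in S\setminus\{i\}}h_{\{i,j\}}\psi\Bigr\|^2=2\sum_{a\subset S}\|h_a\psi\|^2+\sum_{T\subset S}Q_T(\psi).
\]
All terms on the right are nonnegative. So if $S$ is a dyadic interval with left half $S'$, then
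\[
\sum_{i\in S'}\Bigl\|\sum_{j\in S\setminus S'}h_{ij}\psi\Bigr\|^2\le2\Sigma(S)+2\Sigma(S')\le4\Sigma(S).
\]
By Lemma~\ref{lem:disjoint}, the sum of $\Sigma(S)$ over the dyadic intervals of one length is at most $2\|f\|^2$. Each $g_i$ is a sum of at most $\ell$ of the functions just bounded, at most one for each length. This gives~\eqref{stars}.

Let $c_i$ be the sum of $\mu(F)\cost(F)$ over all $j>i$ and all $ij$-fibres $F$. Each triple contains three pairs, so Lemmas~\ref{lem:triple} and~\ref{lem:disjoint} give
\begin{equation}\label{costs}
\sum_ic_i\lesssim\|f\|^2.
\end{equation}
A move of $M_i$ determines $j$ and $F$. Hence Lemma~\ref{lem:fibre} and Cauchy--Schwarz give $\ip{g_i}{f'}^2\lesssim\ell^2c_i\ip{f'}{A_if'}$ for every $f'$. Since $A_iB_i=I-B_i$,
\[
\|f-B_if\|^2+\ip{B_if}{A_iB_if}=\ip f{(I-B_i)f}.
\]
Writing $f=(f-B_if)+B_if$, we obtain $\ip{g_i}f^2\lesssim(\|g_i\|^2+\ell^2c_i)\ip f{(I-B_i)f}$. Now $\|f\|^2=\sum_i\ip{g_i}f$, so~\eqref{stars}, \eqref{costs} and Cauchy--Schwarz yield
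\[
\|f\|^2\lesssim\ell^2\sum_i\ip f{(I-B_i)f}.
\]
Thus the positive semidefinite matrix $n^{-1}\sum_iB_i$ has spectral gap at least $1/(Cn\ell^2)$. The matrix $K$ is its $C_1n\ell^2$-th power.
\end{proof}

\section*{Appendix}

\subsection*{Proof of Lemma~\ref{lem:triple}}

The encoding by colours, and the separation of labels from counts, are from~\cite{FQW}. The extra column for edges inside the triple is from~\cite{OAI}.

\medskip\noindent{\bf Cells.}
Rename $i,j,k$ as $1,2,3$, and let $d=d_i$ be the largest of their degrees. A {\em cell} is obtained by fixing the graph outside $T=\{1,2,3\}$ and the number of neighbours in $T$ of each outside vertex. This fixes the number of edges inside $T$. Cells are preserved by the three trades, so we work in a single cell.

An outside vertex with exactly one neighbour in $T$ is a {\em positive column}, coloured by that neighbour. One with exactly two is a {\em negative column}, coloured by its non-neighbour in $T$. If $T$ spans two edges, add a positive column coloured by their common vertex. If $T$ spans one edge, add a negative column coloured by the remaining vertex.

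Let $a_r$ and $c_r$ be the numbers of positive and negative columns of colour $r$. All six numbers are at most $d$. The graphs in the cell correspond bijectively to the colourings with $a_r-c_r=\delta_r$ for all $r$. Here $\delta_r$ differs from the degree of $r$ by a constant, so $\delta_1\ge\delta_2\ge\delta_3$.

The trade on $T\setminus\{r\}$ is the conditional expectation $P_r$ given the set of columns of colour $r$. The pool of $\{1,2\}$ corresponds to the columns of colours $1$ and $2$. Thus
\[
s=a_1+a_2+c_1+c_2,\quad b=a_2+c_1,\quad b_{13}=a_3+c_1,\quad P_3b_{13}=a_3+b(c_1+c_2)/s.
\]
Put
\[
W=a_3+c_1+(a_2-1)^+c_2/s\le3d,
\]
with $0/0=0$. We have $P_3b_{13}\le a_3+2c_1+a_2c_2/s$. If $b\ge2$, then $a_2\ge2$ or $c_1\ge1$, and this is at most $3W$. So $V_3\le4W$ always.

Call the cell {\em exceptional} if it has two columns of each sign and $\delta_1=\delta_2=\delta_3=0$. Define
\[
S(f)=\ip f{(2I-P_1-P_2-P_3)f}.
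\]
We will prove that
\begin{equation}\label{claim}
\E[W(h_{12}f)^2]\le Cd\,S(f)
\end{equation}
for all $f$ of mean zero. In an exceptional cell we also assume that $f$ is orthogonal to the functions that are odd under both column transpositions.

Both sides of~\eqref{claim} are invariant under permutations of columns of the same sign. If~\eqref{claim} fails, then the difference of the two sides has an eigenspace that is invariant under these permutations and whose nonzero elements all violate~\eqref{claim}. An invariant space that is not fixed pointwise by a transposition contains a nonzero function that is odd under it. So it suffices to treat the following functions:
\begin{itemize}
\item[(a)] $f$ is odd under a transposition of two columns of a sign that has at least three columns;
\item[(b)] one sign has exactly two columns, $f$ is odd under their transposition, and $f$ is invariant under permutations of the other sign;
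\item[(c)] each sign has two columns, $f$ is odd under both transpositions, and the cell is not exceptional;
\item[(d)] $f$ is invariant under all the permutations.
\end{itemize}

\medskip\noindent{\bf Odd functions.}
Let $f$ be odd under the transposition $\tau$ of columns $u$ and $v$. Let $f_r$ equal $f$ when exactly one of $u,v$ has colour $r$, and $0$ otherwise. Then $P_rf=P_rf_r$ and $\sum_rf_r^2=2f^2$. Hence
\[
S(f)=\E e,\qquad\text{where }e=\sum_r(f_r-P_rf_r)^2.
\]
Let $\mathcal C_{rr'}$ be the set of colourings in which the colours of $u,v$ form the set $\{r,r'\}$. On $\mathcal C_{12}$ we have $h_{12}f=f$, and elsewhere $(h_{12}f)^2\le e$. In case (c) this already proves~\eqref{claim}. Indeed, no colouring lies in $\mathcal C_{12}$ for both transpositions, since that would force all $\delta_r=0$.

In cases (a) and (b) it remains to show that
\begin{equation}\label{goal}
\E[\one_{\mathcal C_{12}}Wf^2]\lesssim d\,\E e.
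\end{equation}
Call a move $\sigma\to\sigma'$ between colourings {\em legal} if it preserves a colour class that contains exactly one of $u,v$. For such a move, $(f(\sigma)-f(\sigma'))^2\le2e(\sigma)+2e(\sigma')$. Let $t_r$ count the columns of colour $r$ with the sign of $u$, let $t'_r$ count those with the other sign, and put $t=t_1+t_2+t_3$.

{\em Case (a).} Let $\sigma\in\mathcal C_{12}$, say with $u$ of colour $1$. Let $z$ be a column of colour $3$ with the sign of $u$. Recolour $(u,v,z)$ by
\[
(1,2,3)\to(1,3,2)\to(2,3,1)\to(2,1,3).
\]
These three moves are legal and end at $\tau\sigma$, where $f$ equals $-f(\sigma)$. So $f(\sigma)^2$ is at most a constant times the sum of $e$ along this path. For fixed $z$, each colouring lies on boundedly many such paths. Summing over $\sigma$ and $z$ gives
\begin{equation}\label{cycle}
\E[\one_{\mathcal C_{12}}t_3f^2]\lesssim t\,\E e.
\end{equation}

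Next let $r\in\{1,2\}$. From $\sigma\in\mathcal C_{12}$, take a column of each sign, both of colour $r$ and different from $u,v$, and recolour them $3$. This is a legal move to some $\sigma'\in\mathcal C_{12}$, so $f(\sigma)^2\lesssim f(\sigma')^2+e(\sigma)+e(\sigma')$. Give the move weight $1/\max\{t'_r,t'_3+1\}$, evaluated at $\sigma$. The total weight entering $\sigma'$ is at most $t_3(\sigma')$. Summing over the moves and using~\eqref{cycle}, we get
\[
\E[\one_{\mathcal C_{12}}Uf^2]\lesssim t\,\E e,\qquad\text{where }U=t_3+\sum_{r=1,2}(t_r-1)\min\Bigl\{1,\frac{t'_r}{t'_3+1}\Bigr\}.
\]
So~\eqref{goal} follows once we show that $W\lesssim dU/t$ on $\mathcal C_{12}$.

Suppose that $u,v$ are negative. For $r=1,2$, either $c_r\le c_3$, or $c_r>c_3$ and then $a_r>a_3$ because $\delta_r\ge\delta_3$. In both cases $c_r-1\le U$. Hence $3U\ge t-2\ge t/3$, which is enough.

Suppose that $u,v$ are positive. We may assume $a_3<t/6$, since otherwise $U\ge t/6$. We have
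\[
2dU\ge2da_3+(a_1-1)c_1+(a_2-1)c_2.
\]
This bounds the first and third terms of $W$, since $t\le3d$ and $s\ge5t/6$. For the second term, choose $r\in\{1,2\}$ with $a_r$ largest. Since $a_1+a_2\ge\max\{3,5t/6\}$, we have $a_r-1\ge t/5$. Also $c_r=a_r-\delta_r\ge c_1$. So $c_1\le5(a_r-1)c_r/t$, as required.

{\em Case (b).} Now $f^2$ and $e$ are constant on each of $\mathcal C_{12},\mathcal C_{13},\mathcal C_{23}$. Let the $t'_r$ refer to $\mathcal C_{12}$, and suppose that $t'_1,t'_2\ge1$. Then the sizes of the three sets are in the ratio $(t'_3+1):t'_2:t'_1$. Start with $u,v$ coloured $1,2$, and choose columns $z,z'$ of the other sign coloured $1,2$. Recolour $v,z'$ to $3$, then $u,z$ to $2$, and then $v,z'$ to $1$. These moves are legal, and together they change the sign of $f$. Therefore
\[
\min\Bigl\{1,\frac{\min\{t'_1,t'_2\}}{t'_3+1}\Bigr\}\,\E[\one_{\mathcal C_{12}}f^2]\lesssim\E e,
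\]
and this is trivial if $t'_1t'_2=0$. If $u,v$ are negative, then $a_1,a_2>a_3$ and the first factor is $1$. If they are positive, then $W=c_1\le c_2$ and the factor is at least $W/(2d)$. This proves~\eqref{goal}.

\medskip\noindent{\bf Invariant functions.}
In case (d), $f$ depends only on $x=(x_1,x_2,x_3)$, where $x_r=\min\{a_r,c_r\}$. Put $\Delta_r=|\delta_r|$. The sum $N=x_1+x_2+x_3$ is fixed, and we may assume $N\ge1$. Counting colourings shows that $x$ has probability
\[
\omega(x)=\text{const}\cdot\prod_r\frac1{x_r!\,(x_r+\Delta_r)!}.
\]
We use the same formula and constant to define $\omega(y)$ for nonnegative triples $y$ with sum $N-1$.

Let $z_r=N+\Delta_r\le4d$, and let $z_{\min}\le z_{\rm mid}\le z_{\max}$ be these numbers in order. The third term of $W$ is at most $x_2$, and $a_3+c_1\le x_3+x_1+\min_r\Delta_r$. So $W\le z_{\min}$. It therefore suffices to show that every eigenvalue $2-\eta$ of $P_1+P_2+P_3$ on invariant functions of mean zero satisfies
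\begin{equation}\label{eta}
\eta\gtrsim z_{\min}/z_{\max}.
\end{equation}
In this part, $(i,j,k)$ denotes any ordering of $(1,2,3)$.

{\em A coupling.} We need an explicit form of the coupling of adjacent totals in~\cite{FQW}. Take a uniform colouring with colours $j,k$ whose counts $(y_j,y_k)$ have a given sum. Say that $j$ {\em owns} the positive columns of colour $j$ and the negative columns of colour $k$, and that $k$ owns the rest. They own $n_j=a_j+c_k$ and $n_k=a_k+c_j$ columns respectively, and these two numbers are not random.

Add one column of each sign. Choose the owners of the new columns as in a uniform split into parts of sizes $n_j+1$ and $n_k+1$. If one vertex receives both, it hands a uniform old column to the other. The new colouring is uniform, and exactly one of $y_j,y_k$ has increased by $1$. It is $y_j$ with probability
\[
\theta_{ij}(y)=\frac{(n_j+1)(n_k+1)+(n_j+1)c_k+(n_k+1)a_k}{(n_j+n_k+1)(n_j+n_k+2)}.
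\]
The numerator is at least $\max\{n_j+1,n_k+1\}\,(\Delta_k+y_j+y_k+1)$. Hence, for $y$ with sum $N-1$,
\begin{equation}\label{theta}
\theta_{ij}(y)\ge\frac{z_k}{4(z_j+z_k)}\qquad\text{if }y_i\le(N-1)/2.
\end{equation}

{\em A chain for the differences.} Let $\omega_i(t)=\sum_{y:\,y_i=t}\omega(y)$. Define a Markov kernel $\mathcal K$ on pairs $(i,t)$ with $0\le t<N$ as follows. From $(i,t)$, choose $y$ with $y_i=t$ with probability $\omega(y)/\omega_i(t)$, and then move to $(j,y_j)$ with probability $\theta_{ij}(y)$. For a function $\phi$ with differences $\gamma(t)=\phi(t+1)-\phi(t)$, the coupling gives
\begin{equation}\label{diff}
\E[\phi(x_j)\mid x_i=t+1]-\E[\phi(x_j)\mid x_i=t]=-\sum_{t'}\mathcal K\bigl((i,t),(j,t')\bigr)\gamma(t').
\end{equation}
Put $\pi(i,t)=\Cov(x_i,\one[x_i>t])>0$. Multiply~\eqref{diff} by $\pi(i,t)$ and sum over $t$ and $i\ne j$. The left side becomes
\[
\sum_{i\ne j}\Cov(x_i,\phi(x_j))=-\Cov(x_j,\phi(x_j))=-\sum_{t'}\pi(j,t')\gamma(t').
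\]
So $\pi$ is stationary for $\mathcal K$.

Let $f$ be an eigenfunction with eigenvalue $2-\eta$, where we may assume $\eta<1$. Then $P_if$ is a function of $x_i$. Let $\gamma(i,t)$ be its differences, which are not all zero. Applying $P_i$ to the eigenvalue equation and using~\eqref{diff} gives $\mathcal K\gamma=-(1-\eta)\gamma$. By stationarity,
\begin{equation}\label{form}
2\eta\sum_{i,t}\pi(i,t)\gamma(i,t)^2=\sum_y\omega(y)\sum_{i\ne j}\frac{\pi(i,y_i)}{\omega_i(y_i)}\,\theta_{ij}(y)\bigl(\gamma(i,y_i)+\gamma(j,y_j)\bigr)^2.
\end{equation}

{\em The size of $\pi$.} By Vandermonde's identity, the convolution of the weights of $j$ and $k$ is
\[
v(M)=\binom{2M+\Delta_j+\Delta_k}{M}\frac1{(M+\Delta_j)!\,(M+\Delta_k)!}.
\]
Put $q(0)=0$, and for $M\ge1$ put
\[
q(M)=\frac{v(M-1)}{v(M)}=\frac{M(M+\Delta_j)(M+\Delta_k)(M+\Delta_j+\Delta_k)}{(2M+\Delta_j+\Delta_k)(2M+\Delta_j+\Delta_k-1)}\asymp M\bigl(M+\min\{\Delta_j,\Delta_k\}\bigr).
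\]
Sequences $u(M)$ for which $M!\,u(M)$ is log-concave are closed under convolution~\cite{Wal}. Hence $q(M)/M$ is nondecreasing. The formula shows that $q(M)/M^4$ is nonincreasing. So $q(M)-q(M-1)$ lies between $q(M)/M$ and $4q(M)/M$. It follows that all increments of
\[
\chi(t)=t(t+\Delta_i)-q(N-t),\qquad 0\le t\le N,
\]
are within constant factors of $z_i+\min\{z_j,z_k\}$.

Now $\pr(x_i=t)\chi(t)=\omega_i(t-1)-\omega_i(t)$, where $\omega_i(-1)=\omega_i(N)=0$. Thus $\omega_i(t)=\Cov(\chi(x_i),\one[x_i>t])$. Increasing functions of $x_i$ have nonnegative covariance, so
\begin{equation}\label{pi}
\omega_i(t)\asymp\bigl(z_i+\min\{z_j,z_k\}\bigr)\,\pi(i,t).
\end{equation}

For each $y$, at least two indices $i$ satisfy the condition in~\eqref{theta}, so every pair of indices contains one. Also $(z_j+z_k)(z_i+\min\{z_j,z_k\})\le4z_{\rm mid}z_{\max}$, and any three reals satisfy $\sum_{i<j}(\gamma_i+\gamma_j)^2\ge\sum_i\gamma_i^2$. Write $\Xi=\sum_y\omega(y)\sum_i\gamma(i,y_i)^2$. By~\eqref{theta} and~\eqref{pi}, the right side of~\eqref{form} is at least a constant times $\Xi/(z_{\rm mid}z_{\max})$. By~\eqref{pi}, the sum on the left is at most a constant times $\Xi/z_{\rm mid}$. This proves~\eqref{eta}, and with it~\eqref{claim}.

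\medskip\noindent{\bf Conclusion.}
We have $S\ge0$ on functions of mean zero, including the odd functions excluded from~\eqref{claim}. So $H_T=3I-P_1-P_2-P_3$ is at least $I$ on these functions, and $Q_T(f)=\ip f{H_T(H_T-I)f}\ge S(f)$. Take $f$ to be $\psi$ minus its mean on the cell. Copies occur only in exceptional cells, so~\eqref{claim} and $V_3\le4W$ settle every other cell.

In an exceptional cell, write $f=f'+f''$, where $f''$ is the component that is odd under both transpositions. Then $S(f)=S(f')+S(f'')$, and~\eqref{claim} applies to $f'$. The only special fibre is the set $F$ where $a_3=c_3=0$. It contains $\mathcal C_{12}$, so outside $F$ the contribution of $f''$ is bounded using $(h_{12}f'')^2\le e$.

On $F$ we have $b_{13}\le2$ and $W\ge1/2$. If vertex $3$ is adjacent to $1$ or $2$, it is negligible. Otherwise $T$ spans no edge, since $c_3=0$, and vertex $3$ is a copy whose set $Y$ consists of the negative columns. Then $g-\Pi_3g=h_{12}f'$ on $F$, and~\eqref{claim} gives the required bound. \qed

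\subsection*{Proof of Lemma~\ref{lem:disjoint}}

We follow~\cite{OAI}. By expanding $\|H\psi\|^2$, it suffices to show that the sum of $\ip{h_a\psi}{h_{a'}\psi}$ over disjoint pairs $a,a'$ is nonnegative.

Fix $a$ and $a'$. Condition on the graph outside $a\cup a'$, on the edges inside $a$ and inside $a'$, and on the numbers of neighbours of each outside vertex in $a$ and in $a'$. A graph is then a triple $(M,A,A')$. Here $M$ is the $2\times2$ adjacency matrix between $a$ and $a'$, and it has a fixed sum. The sets $A$ and $A'$ describe the splits of the remaining parts of the two pools. Their sizes are determined by the row sums and the column sums of $M$ respectively. The trade on $a$ conditions on $A'$ and the column sums, and the trade on $a'$ conditions on $A$ and the row sums.

Let $J$ be the event that $M$ is a permutation matrix. Let $\tau$ exchange the two permutation matrices and fix everything else. If the sum of $M$ is not $2$, then $J$ is empty and the two conditionings are independent. In that case $h_a$ and $h_{a'}$ commute and the inner product is nonnegative.

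Suppose that the sum is $2$. The operator $\tau$ and the averagings over $A$ and over $A'$ commute with each other and with $h_a,h_{a'}$. On functions odd under $\tau$, both $h_a$ and $h_{a'}$ act as the identity. On functions killed by one of the averagings, one of $h_a,h_{a'}$ acts as the identity, so these contribute a nonnegative amount. The remaining component $\psi_0$ of $\psi$ depends only on the row and column sums of $M$. Then $h_a\psi_0$ vanishes unless the column sums are $(1,1)$, and $h_{a'}\psi_0$ vanishes unless the row sums are $(1,1)$. So their product is supported on $J$. In all cases,
\[
2\ip{h_a\psi}{h_{a'}\psi}\ge\sum_{c\in\{a,a'\}}\Bigl(\tfrac14\|(I-\tau)h_c\psi\|^2-\|\one_Jh_c\psi_0\|^2\Bigr).
\]

On $J$, the function $h_c\psi_0$ is the average of $h_c\psi$ over $J$. By Jensen's inequality, it is now enough to prove the following for a function $g$ of mean zero on a fibre with pool $X$ and $b\ge1$:
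\begin{equation}\label{slice}
\sum_{\{u,v\}\subset X}\frac{(\E[g\one_{J_{uv}}])^2}{\pr(J_{uv})}\le\frac14\sum_{\{u,v\}\subset X}\|(I-\tau_{uv})g\|^2.
\end{equation}
Here $J_{uv}$ is the event that $u$ and $v$ are assigned to different vertices of the pair, and $\tau_{uv}$ exchanges them.

The right side of~\eqref{slice} is $\frac s2\ip g{Lg}\ge\frac s2\|g\|^2$. Consider the Gram matrix of the $\one_{J_{uv}}$, divided by their common mean. Its entry is $1$ for equal pairs, $1/2$ for pairs sharing one element, and some $\theta\in[0,1]$ for disjoint pairs. On vectors with sum zero, its possible eigenvalues are $1+(s-4)/2-(s-3)\theta$ and $\theta$, and both are at most $s/2$. The numbers $\E[g\one_{J_{uv}}]$ have sum zero, because $\sum\one_{J_{uv}}$ is constant. So the left side of~\eqref{slice} is at most $\frac s2\|g\|^2$. \qed

\subsection*{Running time of a round: proof of Lemma~\ref{lem:round}}

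A switching changes four neighbourhoods, each in two places. All structures below are built in time $\Ot(m)$ at the start of a round, and are updated in time $\Ot(1)$ per switching.

\medskip\noindent{\bf The lists.}
Keep each $N(u)$ in a balanced search tree with subtree sizes. For each $t$, keep all vertices in such a tree ordered by $\kappa_t$. At the start of a visit to $i$, spend time $\Ot(d_i)$ to build a second tree for each $t$, containing $N[i]$ in the same order. Positions in the $t$-th list of $i$ are then found by binary search in the two trees. We can thus make the type I selection, and evaluate $\rho_I$ by summing over $t$ and $r$, in time $\Ot(1)$.

\medskip\noindent{\bf Comparing neighbourhoods.}
At the start of the round choose a uniform injection $\iota:[n]\to\{0,\ldots,2^\ell-1\}$. Store each $\iota(N(u))$ as a binary trie. Use the standard device of giving equal subtries the same name, by means of a dictionary indexed by the names of the two children. Subtries can then be compared in constant time. So for any dyadic block, the first $z$ elements of $\iota(D_{ij})$ in the block can be listed in time $\Ot(z)$.

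The names of the roots identify the groups of vertices with equal neighbourhoods. For each degree, keep these groups in a search tree ordered and weighted by size. This supports the type II selection and the evaluation of $\rho_{II}$.

\medskip\noindent{\bf Drawing from $D=D_{ij}$.}
We adapt the idea of $\ell_0$-sampling from streaming algorithms. Let $\Lambda=C_2\ell$, where $C_2$ is large compared with $C_1$. Find the largest $h\le\ell$ such that $[0,2^h)$ contains at most $\Lambda$ elements of $\iota(D)$. Call an element of $D$ {\em visible} if its image is among the first $8\Lambda$ elements of $\iota(D)$ in its dyadic block of length $2^h$.

Choose a uniform block of this length and a uniform position in $[8\Lambda]$, and return the element of $D$ in that position if there is one. After $\Lambda^2$ unsuccessful trials, abandon the step. A type I step is also abandoned if $u$ is not visible.

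For fixed $\iota$, all visible elements are returned with the same probability, and this probability depends only on $D$. So every step remains symmetric. Hence so does the transition matrix $\widehat K$ of the round, which is an average over $\iota$. Each step takes time $\Ot(1)$, and a visit to $i$ takes expected time $\Ot(d_i+R_i)$. So a round takes expected time $\Ot(R)$.

\medskip\noindent{\bf Comparison with the idealised round.}
Fix a nonempty set $D$ and put $\lambda_h=|D|2^{h-\ell}$. Call $\iota$ {\em good} for $D$ if, for every $h$, every block of length $2^h$ contains between $\lambda_h/2-\Lambda/4$ and $2\lambda_h+\Lambda/4$ elements of $\iota(D)$. By the Chernoff bound for the hypergeometric distribution, this fails with probability at most $e^{-\Lambda/C}$ when $C_2$ is large.

If $\iota$ is good, the chosen $h$ satisfies $1\le\lambda_h\le5\Lambda/2$. Then every element is visible and each trial succeeds with probability at least $1/(8\Lambda)$. So the draw is within $e^{-\Lambda/8}$ of uniform in total variation.

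Run an idealised round independently of $\iota$, and couple the actual round to it until they first differ. The idealised round makes $O(C_1\ell^2R)$ draws in expectation, from sets that do not depend on $\iota$. So for $C_2$ large the two rounds differ with probability at most $1/8$, whatever the initial graph. The symmetric matrix $\widehat K-K$ therefore has absolute row sums at most $1/4$, and hence norm at most $1/4$. Lemma~\ref{lem:gap} now gives $\|\widehat Kf\|\le\frac12\|f\|$ for $f$ of mean zero.

Finally, there are $n^{O(m)}$ injections $\iota$. For each of them, the step matrices have order at most $n^{2m}$ and rational entries computable in polynomial time. So $\widehat K$ can be computed by exact linear algebra in time $n^{O(m)}$. \qed

\end{document}
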